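# Cayley cobordisms between the desingularizations of a conically singular associative submanifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a path of co-closed $G_2$-structures passes through an associative submanifold with a Harvey–Lawson $T^2$-cone singularity, one smooth associative is replaced by two. Doan and Walpuski asked whether these two are joined by a Cayley cobordism, as their proposed Floer homology of $G_2$-manifolds requires. We prove that they are, at every transverse transition. The Cayley submanifold is embedded, unobstructed and of index one. It is the 2-handle cobordism of the surgery exact triangle, and it runs in the direction for which the third vertex of the triangle is the associative that has disappeared. First, we construct the local model for the change of topology: a complete coassociative $\mathbf R^4$ in $\mathbf R^7$ whose tangent cone at infinity is the product of a line with the Harvey–Lawson cone. Next, we solve the limiting flow equation on the singular associative by a Wiener–Hopf factorization. Finally, we glue the two solutions.

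## 1 Introduction: Main results

Doan and Walpuski [DW19] have outlined a Floer homology for a $G_2$-manifold $Y$. Its chain complex is built from the monopole Floer complexes of the closed associative submanifolds. Its differential is meant to count Cayley submanifolds of $\mathbf R\times Y$, each acting through the map it induces as a cobordism. The construction is designed to survive the transitions which, according to Joyce [Joy18], associatives undergo along a path $\phi_\tau$ of $G_2$-structures. Two of these are caused by a singular point.

1. An associative crosses itself, and a connected sum is born. The connected sum was constructed by Nordström [Nor13] and Bera [Ber23].
2. An associative $P^1_\tau$, $\tau<0$, develops a Harvey–Lawson (HL) singularity at $\tau=0$ and is replaced by two associatives $P^2_\tau,P^3_\tau$, $\tau>0$. The three are Dehn fillings of one manifold with torus boundary. This transition was established by Bera [Ber23].

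In the second transition one generator is traded for two, and the differential has to make up for the difference. Doan and Walpuski observed that the surgery exact triangle would do this if the following question, from the end of [DW19, Section 3], had a positive answer.

**Question 1.1.** Are $P^2_\tau$ and $P^3_\tau$ joined by a Cayley cobordism whose truncation is the surgery cobordism?

This article answers the question affirmatively.

### Cayley cobordisms at a Harvey–Lawson wall

Let $\phi_\tau$ be a smooth path of co-closed $G_2$-structures on $Y$. Let $P$ be a compact connected conically singular associative for $\phi_0$, with one singular point $o$ modelled on the HL cone $C$. Denote the three HL smoothings of $C$ by $L^1,L^2,L^3$ and their meridians by $\mu_1,\mu_2,\mu_3$. Let $D$ be the Fueter operator of $P$, let $\hat f$ be the $\tau$-derivative of the associative equation at $P$, and let $r$ be the distance to $o$.

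**Definition 1.2.** The pair $(\phi_\tau,P)$ is a **transverse HL wall** if:

- the solutions of $Dv=0$ with $v=O(r^{-1})$ form a line $\mathbf R\hat v$;
- $\langle\hat v,\hat f\rangle_{L^2}\ne0$;
- the $r^{-1}$ term of $\hat v$ is not a multiple of the $r^{-1}$ term of any $L^j$.

These are the assumptions under which the transition is obtained in [Ber23]. Equip $\mathbf R\times Y$ with the Spin(7)-structure $\Phi_\tau=dt\wedge\phi_\tau+\psi_\tau$. The following theorem is proved in Section 6.

**Theorem 1.3.** *Let $(\phi_\tau,P)$ be a transverse HL wall. After permuting the labels cyclically and possibly reversing $\tau$, the following hold for small $|\tau|$.*

(i) *There are closed, embedded, unobstructed associatives $P^1_\tau$ for $\tau<0$ and $P^2_\tau,P^3_\tau$ for $\tau>0$, converging to $P$ as currents. Each $P^j_\tau$ is the Dehn filling of $P^o=P\setminus B(o)$ along $\mu_j$, and $\mu_3\cdot\mu_2=\mu_2\cdot\mu_1=\mu_1\cdot\mu_3=-1$.*

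(ii) *For $\tau>0$ there is a smooth embedded Cayley submanifold $X_\tau\subset(\mathbf R\times Y,\Phi_\tau)$ which converges exponentially to $\mathbf R\times P^3_\tau$ as $t\to-\infty$ and to $\mathbf R\times P^2_\tau$ as $t\to+\infty$. Its truncation is obtained from $[0,1]\times P^3_\tau$ by attaching a 2-handle along the core of the filling, with framing $\mu_2$.*

(iii) *The deformation operator of $X_\tau$ is surjective, and its kernel is spanned by translation in $t$. Thus $X_\tau$ has index one and is isolated modulo translation.*

(iv) *As $\tau\to0$, $X_\tau$ converges to $\mathbf R\times P$ as a current. Rescaled about $(0,o)$ by a constant multiple of $\tau^{-3/4}$, it converges smoothly on compact sets to the submanifold $M$ of Theorem 1.6.*

Part (i) is Bera's transition. We derive it again because the other parts need finer estimates.

By (i) and (ii), $X_\tau$ is one of the three cobordisms in the exact triangle of Kronheimer, Mrowka, Ozsváth and Szabó [KMOS07, Theorem 2.4]. This gives the following consequence.

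**Corollary 1.4.** *With $\mathbf Z/2$ coefficients there is an exact triangle*
$$\widehat{HM}(P^3_\tau)\xrightarrow{\ \widehat{HM}(X_\tau)\ }\widehat{HM}(P^2_\tau)\longrightarrow\widehat{HM}(P^1_{-\tau})\longrightarrow\widehat{HM}(P^3_\tau).$$
*Hence the mapping cone of the map induced by $X_\tau$ has the homology of the associative on the other side of the wall.*

**Remark 1.5.** The direction of $X_\tau$ is dictated by the Cayley equation, and it is a real test of the proposal. A 2-handle cobordism from $P^2_\tau$ to $P^3_\tau$ would have put the filling along $\mu_2-\mu_3$, instead of $P^1_{-\tau}$, at the third vertex.

Theorem 1.3 does not prove that the Doan–Walpuski homology exists or is invariant. We do not exclude further Cayley cobordisms with the same ends, we do not treat the first transition, and the compactness problem for associatives remains open.

### The local model

Write $r_j=|z_j|$ for $z\in\mathbf C^3$, and let $e_2=1$, $e_3=e^{2\pi i/3}$, $e_1=e^{4\pi i/3}$. On $\mathbf R_t\times Z$, where $Z=\{z_1z_2z_3\in[0,\infty)\}\subset\mathbf C^3$, define
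$$f=r_1r_2r_3,\qquad s=\sqrt3\,f^{1/3},\qquad \zeta=t+is,\qquad \xi=\tfrac1{\sqrt2}\sum_j r_j^2e_j .$$
Set $L_c=Z\cap\{\xi=c\}$. Then $L_0=\overline C$, and $L_c$ is a dilate of $L^j$ when $c\in\mathbf R_{>0}e_j$. The next theorem is proved in Section 3.

**Theorem 1.6.** *There is a smooth, properly embedded Cayley submanifold $M\subset\mathbf R\times Z\subset\mathbf R^8$, invariant under the diagonal torus $T^2\subset\mathrm{SU}(3)$ and equivariantly diffeomorphic to $\mathbf C^2$. Its tangent cone at infinity is $\mathbf R\times C$ with multiplicity one, and for some $\gamma>0$*
$$|\xi-\zeta^{2/3}|\lesssim(1+|\zeta|)^{2/3-\gamma}\quad\text{on }M.\tag{1.1}$$

Since $M$ lies in a hyperplane, it is coassociative there. Its slices resemble $L^3$ for $t\ll0$ and $L^2$ for $t\gg0$, with neck size $|t|^{1/3}$.

The exponent $2/3$ has a simple origin. Near $\mathbf R\times C$ the Cayley equation says that $\xi$ is holomorphic in $\zeta$, and smoothness forces the boundary values of $\xi$ onto the three rays $\mathbf R_{\ge0}e_j$. So $\xi$ is the Riemann map onto a sector of angle $2\pi/3$. For the same reason the neck of $X_\tau$ is governed by a nonlocal boundary value problem on $\mathbf R\times P$, which we solve in Section 4.

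**Remark 1.7.** The Cayley and coassociative equations with $T^2$ symmetry have been studied by Lotay [Lot07], Romshoo [Rom25] and Beard [Bea26]. Esfahani and Li [EL24] obtain calibrated submanifolds from a planar equation and prove smoothness through tangent cones, as we do. A bubble with a singular tangent cone at infinity, handled with two weights, appears for Calabi–Yau metrics in [Li19, Szé19]. The factorization in Section 4 is borrowed from the theory of Lévy processes [Rog83, Kwa19].

## 2 Preliminaries: Cayley submanifolds and the Harvey–Lawson cone

This section fixes conventions and records the facts about $C$ and $P$ that we use. The letter $\gamma$ denotes a constant in $(0,1/3)$ which is decreased finitely many times. Implicit constants never depend on $\tau$. A **scaled** $C^k$ norm at a point is the $C^k$ norm on a ball of radius comparable to $r$, after rescaling that ball to unit size.

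### 2.1 The Cayley equation

On $\mathbf R^7=\mathbf R_x\oplus\mathbf C^3$ we take
$$\phi_e=dx\wedge\omega+\operatorname{Re}\Omega,\qquad\psi_e=\tfrac12\omega^2-dx\wedge\operatorname{Im}\Omega .$$
A 4-fold is **Cayley** if it is calibrated by $\Phi=dt\wedge\phi+\psi$.

Suppose the tangent planes of $X$ are nearly Cayley. The graph of a $C^1$-small normal field $u$ is Cayley if and only if $\mathfrak F(u)=0$. Here $\mathfrak F$ is a first order operator with values in a rank four bundle, and its linearization $\mathbb D$ is elliptic [McL98, Section 6]. Two cases are needed.

- On $\mathbf R\times P$ with the structure $\Phi_\tau$, the equation reads $\partial_tu+Du+\tau\hat f=0$ up to quadratic terms in $(u,\tau)$. This fixes the signs of $D$ and $\hat f$. Since $d\psi_0=0$, the operator $D$ is formally self-adjoint [Ber23, Section 5.1]. Thus $\mathbb D=\partial_t+D$ and $\mathbb D^*=-\partial_t+D$.
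- On a coassociative in a hyperplane of $\mathbf R^8$, the operator $\mathbb D$ is equivalent to $(h,\alpha)\mapsto dh+d^*\alpha$ on $\Omega^0\oplus\Omega^2_+$. Its adjoint is equivalent to $d^*\oplus d^+$ on 1-forms.

### 2.2 $T^2$-invariant Cayley submanifolds

Write $z_j=r_je^{i\theta_j}$, $r=|z|$, $q_j=\frac12(r_j^2-r_1^2)$ and $\vartheta=d\theta_2\wedge d\theta_3$. Then $\xi=\sqrt2(q_2e_2+q_3e_3)$. The map $(s,\xi)$ identifies the octant $Z/T^2$ with $[0,\infty)\times\mathbf C$, and $r^2\simeq s^2+|\xi|$. Let
$$S=\mathbf R_{\ge0}e_2+\mathbf R_{\ge0}e_3 .$$
The condition $\xi\in S$ means $r_1\le r_2,r_3$.

On $T^2$-invariant 4-folds in $\mathbf R\times Z$,
$$dt\wedge\operatorname{Re}\Omega=-dt\wedge df\wedge\vartheta,\qquad\tfrac12\omega^2=-dq_2\wedge dq_3\wedge\vartheta .\tag{2.1}$$
The orbits are orthogonal to the octant and have area $4\pi^2V$, where $V=|\nabla f|$. Since $\nabla f\perp\nabla q_j$, the Euclidean metric of the quotient is
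$$dt^2+k^2ds^2+\mathsf g,\qquad k=\frac{s^2}{\sqrt3\,V}\le1 .$$
Here $\mathsf g$ is the metric of a level set of $f$, viewed on the $\xi$-plane. Its area form is $V^{-1}dq_2\wedge dq_3$.

**Lemma 2.1.** *The orbit of the graph of a map $\xi(t,s)$ is Cayley if and only if $d\xi$ is complex linear from $dt^2+k^2ds^2$ to $\mathsf g$. In that case its volume form is $(dt\,df+dq_2\,dq_3)\,d\theta_2\,d\theta_3$. If moreover $\xi$ takes values in the interior of $S$, and $\operatorname{Jac}$ denotes its Euclidean Jacobian, then*

(a) *$|\nabla\xi|^2\lesssim\operatorname{Jac}$ and $|\bar\partial\xi|\lesssim|\xi|s^{-2}|\nabla\xi|$ wherever $|\xi|\le s^2$;*

(b) *$|\partial_s\xi|^2\lesssim\big(\sqrt{q_2/q_3}+\sqrt{q_3/q_2}\big)\operatorname{Jac}$ everywhere.*

*Proof.* The form $V^{-1}(dt\wedge df+dq_2\wedge dq_3)$ is the sum of the two area forms. So the first claims follow from (2.1) and Wirtinger's inequality.

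Both conformal structures depend smoothly on $\xi/s^2$ alone, and they are standard at $\xi=0$. This gives (a).

Let $\Lambda$ be the conformal factor of $d\xi$. Then $\Lambda^2k\simeq\operatorname{Jac}/V$. Euclidean length in the $\xi$-plane is $\lesssim r$ times $\mathsf g$-length, so
$$|\partial_s\xi|^2\lesssim r^2\Lambda^2k^2\lesssim r^2\operatorname{Jac}/V .$$
On $S$ we have $r^2/V\le2(r_2/r_3+r_3/r_2)$. As $r_j^2=2q_j+r_1^2$, this gives (b). ∎

The circles collapsed in $L^1,L^2,L^3$ have directions $\mu_1=(0,1,-1)$, $\mu_2=(-1,0,1)$ and $\mu_3=(1,-1,0)$. The cone is oriented by $-df\wedge\vartheta$, so $\partial P^o$ is oriented by $\vartheta$. This gives the intersection numbers in Theorem 1.3(i). The link $\Sigma$ of $C$ has area $4\pi^2/\sqrt3$, so $C$ has density $\Theta=\pi/\sqrt3<2$.

### 2.3 The Fueter operator near the singular point

Fix coordinates at $o$ in which $\phi_\tau=\phi_e+O(r+|\tau|)$ and $P$ is the graph over $C$ of a field of size $O(r^{1+\gamma})$, with the corresponding bounds on all derivatives. Extend $r$ to a function comparable to 1 away from $o$.

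By [Ber23, Sections 3.3 and 5.1], $D$ differs from the cone operator by $O(r^\gamma)$ in scaled norms. The cone operator is
$$D_C=J(\partial_r-A/r),\qquad J^2=-1,\qquad J(A+1)=-(A+1)J ,$$
where $A$ is a self-adjoint elliptic operator on $\Sigma$. Its only eigenvalues in $(-2,1)$ are $-1$ and $0$, and $-1$ has multiplicity two.

For $c\in\mathbf C$ let $\nu_c$ be the normal field on $C$ which is tangent to $Z$ and satisfies $d\xi(\nu_c)=rc$. Then $|\nu_c|=|c|$, and $\nu_c/r$ is the derivative of $L_c$ at $c=0$. So the $\nu_c$ form the $(-1)$-eigenspace. Linearizing Lemma 2.1 shows that $J\nu_c=\nu_{ic}$, and we also write $J$ for the complex structure of the $\xi$-plane. A direct computation gives
$$\mathbb D_C^*\mathbb D_C=\mathbb D_C\mathbb D_C^*=-\Delta+A(A+1)/r^2 .\tag{2.2}$$
Here $\Delta=\partial_t^2+\partial_r^2+\frac2r\partial_r$ is the Laplacian of $\mathbf R\times\mathbf R^3$ on radial functions. Note that $A(A+1)\ge0$, and that $A(A+1)\geq2$ off the eigenvalues $-1$ and $0$.

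**Lemma 2.2.** *Let $\operatorname{Dom}=\{v\in L^2:Dv\in L^2\}$. There is a linear surjection $\beta:\operatorname{Dom}\to\mathbf C$ with $rv\to\nu_{\beta v}$ in $L^2(\Sigma)$ as $r\to0$. For small $R$ it has the following properties.*

(i) $\langle Dv,v'\rangle-\langle v,Dv'\rangle=-|\Sigma|\,\langle J\beta v,\beta v'\rangle$.

(ii) $|\beta v|\lesssim R^{-1/2}\|v\|_{L^2(r<R)}+R^{1/2}\|Dv\|_{L^2(r<R)}$.

(iii) *If $Dv=pv$ and $|p|R\le1$, then $|rv-\nu_{\beta v}|\lesssim(r/R)^\gamma R^{-1/2}\|v\|_{L^2}$ for $r\le R/2$. If $Dv$ is bounded, then $rv-\nu_{\beta v}=O(r^\gamma)$.*

(iv) *The restriction $D_j$ of $D$ to $\beta^{-1}(\mathbf Re_j)$ is self-adjoint with compact resolvent.*

*Proof.* We use the weighted theory of [LM85], in the form of [Ber23, Section 4.3]. The space $L^2$ has rate $-3/2$, and the only indicial root in $(-2,0)$ is $-1$. Hence $v\in\operatorname{Dom}$ is $\nu_{\beta v}/r$ plus a term of rate $-1+\gamma$, with a local estimate. Rescaling that estimate gives (ii) and (iii).

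The field $D(\nu_c/r)$ has rate $-2+\gamma$. Near $o$ it can be removed by a correction of rate $-1+\gamma$, so $\beta$ is onto. Integration by parts gives (i). Finally, (iv) follows from (i) and the compactness of weighted embeddings. ∎

At a transverse wall each $D_j$ is invertible. Define
$$v_j=-D_j^{-1}\hat f,\qquad\beta v_j=\ell_je_j .$$
By (i), $\langle\hat f,\hat v\rangle=|\Sigma|\,\ell_j\langle Je_j,\beta\hat v\rangle$. Since $\sum e_j=0$, the $\ell_j$ are nonzero and $\sum1/\ell_j=0$. After a cyclic permutation of the coordinates and possibly $\tau\mapsto-\tau$, we may assume
$$\ell_1<0<\ell_2,\ell_3 .$$

## 3 Construction of the local model

This section proves Theorem 1.6. The equation of Lemma 2.1 degenerates at $s=0$. We solve it on $s\ge\eta$, prove growth bounds independent of $\eta$, and take a limit of currents.

### 3.1 Regularized Riemann maps

Let $B$ be the closed upper half of the unit disc, and let $S_\eta=S\cap\{|\xi|\le\eta\}$.

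**Lemma 3.1.** *For each $\eta>0$ there is a homeomorphism $\xi:B\to S_\eta$, smooth in the interior, which sends $-1,0,1$ to $\eta e_3,0,\eta e_2$ and whose graph, shifted by $s\mapsto s+\eta$, generates a Cayley submanifold.*

*Proof.* This is the Riemann mapping theorem for quasilinear systems [Boj57], and we recall the argument. Take continuous maps $u:B\to S_\eta$ and $u':S_\eta\to B$. Freeze $k$ along $u$ and $\mathsf g$ along $u'$. This gives conformal structures on $B$ and $S_\eta$ whose dilatations are bounded in terms of $\eta$.

Let $\Xi$ be the unique normalized conformal homeomorphism between them. The map $(u,u')\mapsto(\Xi,\Xi^{-1})$ is continuous and has precompact image, by the equicontinuity of normalized quasiconformal maps. Both domains are convex, so Schauder's theorem gives a fixed point. It is Hölder continuous, and hence smooth in the interior by elliptic regularity. ∎

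**Lemma 3.2.** *There are $b>0$, $\eta_n\to0$ and $R_n\simeq\eta_n^{3/4}$ such that the rescaled solutions $\xi_n(\zeta)=R_n^{-2}\xi(R_n\zeta)$ satisfy*
$$\limsup_{n\to\infty}\ \sup_{|\zeta|\le R}|\xi_n^{3/2}-b\zeta|\lesssim R^{1-\gamma}\qquad\text{for all }R\ge1 .$$

*Proof.* Extend $F=\xi^{3/2}$ to the unit disc by reflection. Suppose $|\xi|\le m\le R^2$ on $|\zeta|\le R$. We apply Lemma A.1 to $m^{-3/2}F(R\,\cdot)$ with $h=(m/R^2)^{1/4}$. Its hypotheses follow from Lemma 2.1, because $\xi$ is injective and $\sqrt{q_2/q_3}+\sqrt{q_3/q_2}$ is locally integrable on $S$. We obtain a holomorphic function $G$, real on the real axis, with
$$|F-G|\lesssim(m/R^2)^\gamma m^{3/2}\quad\text{on }|\zeta|\le R/2 .\tag{3.1}$$

First take $R=1$ and $m=\eta\to0$. Along a subsequence, $\eta^{-3/2}F$ converges to a holomorphic function, in $L^{3/2}$ on the disc and uniformly on $|\zeta|\le1/2$. The limit is not zero, because $\eta^{-3/2}|F|=1$ on the unit circle and $\eta^{-3/2}\partial_sF$ is bounded in $L^2$. It vanishes at $0$ and preserves the upper half-plane, so its derivative at $0$ is positive. Hence, for any prescribed $\varepsilon_0>0$, the inequality
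$$|F-b_k\zeta|\le\varepsilon_kb_k\varrho_k\quad\text{on }|\zeta|\le\varrho_k\tag{3.2}$$
holds for $k=0$, with $\varrho_0$ independent of $\eta$ and $b_0\simeq\eta^{3/2}$.

Fix a small $\theta>0$, and put $\varrho_k=\theta^k\varrho_0$ and $\sigma_k=b_k^{2/3}\varrho_k^{-4/3}$. Suppose (3.2) holds with $\varepsilon_k$ and $\sigma_k$ small. Apply (3.1) with $R=\varrho_k$ and set $b_{k+1}=G'(0)$. Since $F(0)=0$, the Cauchy estimates for $G-b_k\zeta$ give (3.2) for $k+1$, with
$$\varepsilon_{k+1}=\tfrac12\varepsilon_k+O(\sigma_k^\gamma),\qquad|b_{k+1}/b_k-1|\lesssim\varepsilon_k+\sigma_k^\gamma .$$
In particular $2\sigma_k\le\sigma_{k+1}\lesssim\sigma_k$.

Stop at the first index $K$ for which $\sigma_K$ exceeds a small fixed constant. For $k\le K$ we then have $\varepsilon_k+\sigma_k^\gamma\lesssim2^{-k}+2^{-\gamma(K-k)}$. Thus $b_k\simeq b_0$ and $\varrho_K\simeq\eta^{3/4}$, so $K\to\infty$ as $\eta\to0$.

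Take $R_n=\varrho_K$, and pass to a subsequence along which $R_n^{-2}b_{K-j}$ converges for every $j$. These limits converge geometrically to some $b>0$ as $j\to\infty$. Now (3.2) gives the claim. ∎

### 3.2 The limit and its regularity

Let $M_n$ be the Cayley submanifold generated by $\xi_n$, with $s$ shifted by $\eta_n/R_n\to0$. Its projections to $(t,f)$ and to $\xi$ are injective modulo $T^2$. By Lemma 2.1, its volume in a ball of radius $R$ about the origin is $O(R^4)$.

Let $\mathcal E$ be the set where two of the $z_j$ vanish. On a bounded set, the boundary of $M_n$ converges to $\mathcal E$. In the $h$-neighbourhood of $\mathcal E$ both $f$ and $\min(q_2,q_3)$ are $O(h^2)$, so the volume of $M_n$ there is $O(h^2)$.

A subsequence therefore converges off $\mathcal E$ to a Cayley integral current $M$. Cutting off at distance $h$ shows that $M$ has no boundary on $\mathcal E$. It is $T^2$-invariant and is supported in $\mathbf R\times Z$, with $\xi\in S$. After a dilation it satisfies (1.1).

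By (1.1), the projection of $M$ to $(t,f)$ is proper. Hence for compactly supported $\varphi\ge0$,
$$\int_M\varphi(t,f)\,dt\wedge\operatorname{Re}\Omega=4\pi^2\!\int_{f>0}\varphi\,dt\,df,\qquad\int_M\varphi(\xi)\,\tfrac12\omega^2\le4\pi^2\!\int_S\varphi\,dq_2\,dq_3 .\tag{3.3}$$

Every tangent cone at infinity is supported in $\{\xi=0\}$, and it has multiplicity one by the first identity. So it equals $\mathbf R\times C$. Since $\xi\not\equiv0$ on $M$, the monotonicity formula shows that all densities of $M$ are strictly less than $\Theta$.

We use three standard facts about area-minimizing currents [Sim83]:

- two-dimensional cones are sums of planes;
- hypercones in $\mathbf R^5$ are planes;
- a point with a multiplicity one tangent plane is regular.

**Proposition 3.3.** *$M$ is smooth and connected. At any fixed point of $T^2$ its tangent space is the $(z_2,z_3)$-plane.*

*Proof.* We examine a tangent cone $M'$ according to the dimension of the orbit. Its density is less than $\Theta<2$.

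*Dimension two.* Here $M'$ is the product of $\mathbf R^2$ with a two-dimensional cone, so it is a plane.

*Dimension one.* By symmetry we may take $z_1=z_2=0$ and $z_3>0$. Then $M'=\mathbf R\times C'$, and the density bound makes the link of $C'$ smooth and connected. On $M'$ we have $z_1z_2\ge0$ and $|z_1|\le|z_2|$. So $z_1=u\bar z_2$ with $0\le u\le1$ wherever $z_2\ne0$.

On the link, $z_1$ and $\bar z_2$ are eigenfunctions with the same eigenvalue. Hence
$$|z_2|^2\nabla u=\operatorname{Re}(z_2\nabla z_1-z_1\nabla z_2)$$
is divergence free, and it is $O(|z_2|)$. Multiply its divergence by $u$, cut off at $|z_2|=h$, integrate, and let $h\to0$. This shows that $u$ is locally constant. By analyticity $M'$ lies in the five-dimensional subspace $\{x=0,\ z_1=u\bar z_2\}$, so it is a plane.

*Dimension zero.* Now $M'$ is $T^2$-invariant and lies in $\mathbf R\times Z$, with $\xi\in S$. Its link avoids the $t$-axis. Otherwise a tangent cone of $M'$ would be the product of that axis with a $T^2$-invariant special Lagrangian cone. The moment map $\xi$ vanishes on such a cone, so it would be $C$, contradicting the density bound. By the first two cases the link is smooth, and it is connected.

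On the link, the set $U=\{z_2z_3\neq0\}$ has complement of codimension at least two. On $U$ we have $\Delta r_j=(|\nabla\theta_j|^2-3)r_j$. Also $|\nabla\theta_1|^2=(r_2^2+r_3^2)/V^2$, and similarly for the other indices. Thus for $j=2,3$,
$$\operatorname{div}(r_j\nabla r_1-r_1\nabla r_j)=r_1r_j(r_j^2-r_1^2)/V^2\ge0 .$$
The vector field is bounded, so the right side integrates to zero. As $U$ is connected, either $r_1\equiv0$ or $r_1\equiv r_2\equiv r_3$. The second alternative contradicts the density bound. In the first, $M'$ is a $T^2$-invariant hypercone in $\mathbf R^5$, hence the $(z_2,z_3)$-plane.

Finally, $M$ is connected because its density at infinity is less than 2. ∎

Let $\rho=(t^2+r^2)^{1/2}$. On $M$ we replace $r$ and $\rho$ by their maxima with 1. By (1.1), $r\gtrsim\rho^{1/3}$.

**Proposition 3.4.**

(i) *$M$ has bounded geometry at scale $r$. Where $r/\rho$ is small, it is a graph over $\bigcup_t\{t\}\times L_{t^{2/3}}$ with scaled $C^3$ norm $O((r/\rho)^\gamma)$. Here $t^{2/3}$ is the boundary value of $\zeta^{2/3}$.*

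(ii) $\int_{M\cap\{\rho\le R\}}|\partial_t^\perp|^2\lesssim R^{4/3}$.

*Proof.* Take points tending to infinity, translate them to $t=0$, and rescale by their value of $r$. By (1.1), along a subsequence the rescaled $\xi$ converges to a constant $c\in\partial S$. The limit current is then $\mathbf R\times L_c$, with multiplicity one by (3.3). Allard's theorem gives smooth convergence, away from the axis if $c=0$. This proves bounded geometry.

From the definition of $\xi$, for $c\in\partial S$ and small $\eta$,
$$z\in Z,\quad|\xi(z)-c|\le\eta|c|\quad\Longrightarrow\quad\operatorname{dist}(z,L_c)\lesssim\eta^{1/2}|c|/r .\tag{3.4}$$
Together with (1.1) this gives the $C^0$ estimate in (i). Interpolation with the bounds on higher derivatives gives the $C^3$ estimate.

On a Cayley submanifold $|\partial_t^\perp|^2\operatorname{vol}=\psi_e$, which on $M$ equals $\frac12\omega^2$. So (ii) follows from (3.3) and (1.1). ∎

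**Proof of Theorem 1.6.** Only the topology remains. The action is free on $\{z_2z_3\ne0\}$, and $r_1>0$ there by the strong maximum principle. The other isotropy groups are the circles $\mu_2$, $\mu_3$ and the whole torus. So $M/T^2$ is a surface with corners, and its interior is $\{f>0\}$.

The projection of the interior to the open $\zeta$ half-plane is proper and locally quasiregular. It has degree one by (3.3), so it is a homeomorphism. By Proposition 3.4, $M/T^2$ has one end, bounded by one ray of each circular isotropy type. It is therefore a half-plane with at least one corner.

Near each fixed point, $M$ is tangent to the $(z_2,z_3)$-plane, which already gives equality in the second part of (3.3). So there is only one corner. The orbit space and isotropy groups are those of $\mathbf C^2$, and they determine the $T^2$-manifold [OR70]. ∎

## 4 The limiting flow line

In this section we solve $\partial_tv+Dv+\hat f=0$ on $\mathbf R\times P$, with $\beta v$ moving along $\partial S$ from $\ell_3e_3$ to $\ell_2e_2$. The boundary values must lie on the rays, and not merely on the lines containing them, since only then is $L_{\beta v}$ smooth.

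### 4.1 A Wiener–Hopf factorization

In this subsection we complexify the normal bundle and the $\xi$-plane. The letter $i$ is the new imaginary unit, and $J$ is the old complex structure.

For $p\notin\operatorname{spec}D_2$ there is a unique $u_p\in\operatorname{Dom}$ with
$$Du_p=pu_p,\qquad\beta u_p=m(p)e_2-e_3 ,$$
and it depends holomorphically on $p$. We have $v_2-v_3=\ell_3u_0$, so $m(0)=\ell_2/\ell_3>0$. Lemma 2.2(i) gives
$$\operatorname{Im}p\,\|u_p\|^2=\tfrac{\sqrt3}2|\Sigma|\operatorname{Im}m(p).\tag{4.1}$$
Fix $\sigma\in(0,1)$ such that $[-2\sigma,2\sigma]$ avoids the spectra of $D_2$ and $D_3$. Then $m>0$ on this interval.

**Lemma 4.1.** *On the strip $|\operatorname{Re}p|\le\sigma$,*
$$|u_p|\lesssim1/r,\qquad|ru_p-\nu_{\beta u_p}|\lesssim r^\gamma(1+|p|)^\gamma ,$$
*and $m(p)=e^{\pm2\pi i/3}+O(|p|^{-\gamma})$ as $\operatorname{Im}p\to\pm\infty$.*

*Proof.* By Lemma 2.2 and conjugation, we may assume that $\operatorname{Im}p$ is large and positive. Let $u=u_p/|\beta u_p|$. Then $\|u\|\lesssim|p|^{-1/2}$ by (4.1). Since $\beta(ru)=0$ and $(D-p)(ru)=[D,r]u$, we also have $\|ru\|\lesssim|p|^{-3/2}$.

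Use Lemma 2.2(iii) where $r\lesssim1/|p|$, and interior estimates at scale $1/|p|$ elsewhere. This gives the two pointwise bounds for $u$, as well as $r|\nabla u|\lesssim1/r+|p|$.

The component $\xi(r)$ of $ru$ in the $(-1)$-eigenspace of $A$ therefore satisfies
$$J\xi'=p\xi+O\big(r^{\gamma-1}(1+r|p|)\big).$$
Project to the $i$-eigenspace of $J$, multiply by $e^{ipr}$, and integrate over a fixed interval starting at $r=0$. This shows that the projection of $\beta u$ is $O(|p|^{-\gamma})$. The projection of $e_3$ is $e^{2\pi i/3}$ times that of $e_2$. Hence $|m-e^{2\pi i/3}|\lesssim|p|^{-\gamma}(1+|m|)$. In particular $m$ is bounded, and all the claims follow. ∎

**Lemma 4.2.** *There are probability measures $\pi_2,\pi_3$ on $[2\sigma,\infty)$ such that the functions*
$$H_j(p)=\int\frac y{y+p}\,d\pi_j(y)$$
*satisfy $m(p)=m(0)H_2(-p)/H_3(p)$. They do not vanish on $\operatorname{Re}p\geq-\sigma/2$, and there*
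$$\ell_jH_j(p)=c_1\,p^{-2/3}\big(1+O(|p|^{-\gamma})\big)\quad\text{as }p\to\infty ,$$
*with the same constant $c_1>0$ for $j=2,3$.*

*Proof.* By (4.1), $m$ preserves the upper half-plane. Its exponential representation [SSV12, Chapter 6] is
$$\log\frac{m(p)}{m(0)}=\int_{|y|\ge2\sigma}\Big(\frac1{y-p}-\frac1y\Big)\theta(y)\,dy,\qquad0\le\theta\le1 .$$
Define $\log H_2(p)$ and $\log H_3(p)$ as $\int_{2\sigma}^\infty\big(\frac1{y+p}-\frac1y\big)\theta(\pm y)\,dy$, with signs $+$ and $-$ respectively. This gives the factorization. Each $\log H_j$ has at most logarithmic growth on $\operatorname{Re}p\ge-\sigma$.

By Lemma 4.1, $\log m(p)-\frac23\log\frac{1+p}{1-p}=O(|p|^{-\gamma})$ on the strip. Cauchy integrals over the two edges of the strip write this function as $h_-+h_+$. Here $h_\pm$ is holomorphic and $O(|p|^{-\gamma}\log|p|)$ on $\pm\operatorname{Re}p\ge-\sigma/2$. Then
$$\log\big(m(0)H_2(-p)(1-p)^{2/3}\big)-h_-=\log\big(H_3(p)(1+p)^{2/3}\big)+h_+$$
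defines an entire function of logarithmic growth, so it is constant. Since $m(0)=\ell_2/\ell_3$, this gives the asymptotics.

Finally, $H_j$ maps the upper half-plane to the lower one, is positive on $(-2\sigma,\infty)$, equals 1 at the origin, and vanishes at infinity. It is thus a Stieltjes function of the stated form [SSV12, Chapter 7]. ∎

### 4.2 Existence and asymptotics

On $\mathbf R\times P$, let $\rho$ be a smooth function which is comparable to $\min(1,(t^2+r^2)^{1/2})$ and equals 1 for $|t|\ge1$. Near the singular line we write $\zeta=t+ir$.

**Proposition 4.3.** *There are a solution $v$ of $\partial_tv+Dv+\hat f=0$, a continuous path $\xi_0:\mathbf R\to\partial S$, and a constant $c_0>0$ with the following properties.*

(i) *$\xi_0(t)\in\mathbf R_{>0}e_3$ for $t<0$, and $\xi_0(t)\in\mathbf R_{>0}e_2$ for $t>0$. Moreover $|t^k\xi_0^{(k)}|\lesssim_k|\xi_0|$, and $\xi_0(t)=c_0t^{2/3}(1+O(|t|^\gamma))$ as $t\to0$.*

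(ii) *$(rv,\xi_0)$ converges exponentially to $(rv_3,\ell_3e_3)$ as $t\to-\infty$, and to $(rv_2,\ell_2e_2)$ as $t\to+\infty$.*

(iii) $|rv-\nu_{\xi_0(t)}|\lesssim r^\gamma$.

(iv) *$|rv-\nu_{c_0\zeta^{2/3}}|\lesssim\rho^{2/3+\gamma}$ near $(0,o)$. In particular $|v|\lesssim\rho^{2/3}/r$ everywhere.*

*Proof.* Define
$$v(t)=v_3+\frac{\ell_3}{2\pi i}\int_{\operatorname{Re}p=\sigma/2}e^{pt}H_3(-p)\,u_{-p}\,\frac{dp}p .$$
The integral converges absolutely by Lemmas 4.1 and 4.2. It is real, and $v$ solves the equation. Moving the contour to $\operatorname{Re}p=-\sigma/2$ picks up the residue $v_2-v_3$, which gives (ii). Lemma 4.1 gives (iii), with
$$\xi_0(t)=\ell_3e_3+\frac1{2\pi i}\int e^{pt}\big(\ell_2H_2(p)e_2-\ell_3H_3(-p)e_3\big)\frac{dp}p .$$
Inserting the formula for $H_j$, we obtain
$$\xi_0(t)=\ell_je_j\int(1-e^{-y|t|})\,d\pi_j(y),$$
where $j=2$ for $t>0$ and $j=3$ for $t<0$. This gives the positivity and the derivative bounds in (i). Inverting $H_j(p)/p$ along $\operatorname{Re}p=1/|t|$ gives the asymptotics, with $c_0=c_1/\Gamma(5/3)$.

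For (iv), suppose that $|v|\lesssim\rho^a/r$ for some $a\in[0,2/3]$. This holds for $a=0$. Put $v'=v-\nu_{c_0\zeta^{2/3}}/r$. Interior estimates give
$$|\mathbb D_Cv'|+r|\nabla\mathbb D_Cv'|\lesssim\rho^ar^{\gamma-2}.$$
By (2.2), the function $N=r\|v'\|_{L^2(\Sigma)}$ satisfies, on a small half-disc,
$$-(\partial_t^2+\partial_r^2)N\lesssim\rho^ar^{\gamma-2}.$$
By (i) and (iii), its boundary values on $r=0$ are $O(|t|^{2/3+\gamma})$.

Compare $N$ with a multiple of $|\zeta|^{a+\gamma}\varphi(\arg\zeta)$, where
$$-\varphi''-(a+\gamma)^2\varphi=\sin^{\gamma-2},\qquad\varphi(0)=\varphi(\pi)=1 .$$
Since $a+\gamma<1$ and $\sin^{\gamma-1}$ is integrable, $\varphi$ is positive and bounded. Hence $N\lesssim\rho^{a+\gamma}$, and interior estimates give $|v'|\lesssim\rho^{a+\gamma}/r$. So $a$ can be raised to $\min(2/3,a+\gamma)$. Finitely many steps prove (iv). ∎

## 5 Linear analysis on the model spaces

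This section proves the vanishing theorems behind the linear estimate of Section 6. The main point is to recover the boundary condition along the singular line after the neck has collapsed.

**Definition 5.1.** Fix a small $\delta\in(0,1/20)$. For a positive function $W$ set
$$\|u\|_W=\sup\frac{r\,(r/\rho)^\delta|u|}{W(\rho)},\qquad\|u\|_W'=\sup\frac{r^2(\rho/r)^\delta|u|}{W(\rho)} .$$
We write the subscript $a$ when $W=\rho^a$. We shall use the weights
$$a_+=\tfrac23-\delta\quad\text{for }\mathbb D,\qquad a_-=-\tfrac56\quad\text{for }\mathbb D^* .$$

Let $u$ solve $\mathbb Du=0$ or $\mathbb D^*u=0$ on $\mathbf R\times P$ or $\mathbf R\times C$, with $\|u\|_W<\infty$. For a test function $\varphi(t)$ supported away from $0$, the field $u_\varphi=\int\varphi u\,dt$ satisfies $Du_\varphi=\pm u_{\varphi'}$. It therefore has a boundary value $\xi_u(\varphi)=\beta u_\varphi$, and $\xi_u$ is a distribution.

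We say that $u$ satisfies the **mixed condition** if $\xi_u$ takes values in $\mathbf Re_3$ on $t<0$ and in $\mathbf Re_2$ on $t>0$. When $|u|\lesssim r^{-1-\delta}$, the distribution $\xi_u$ is defined on all of $\mathbf R$. We then say that $u$ satisfies a **constant condition** if $\xi_u$ takes values in a single line $\mathbf Re_j$.

### 5.1 Liouville theorems

**Lemma 5.2.** *On $\mathbf R\times L^j$, a solution of $\mathbb Du=0$ or $\mathbb D^*u=0$ with $|u|\lesssim r^{-1-\delta}$ vanishes.*

*Proof.* Cut off $u$ at $r\simeq R$. The resulting error has $L^2$ norm $O(R^{-1/2-\delta})$ on every slice.

Let $\varphi$ have Fourier transform in $C_c^\infty(\mathbf R\setminus0)$. The Fueter operator $D_{L^j}$ is self-adjoint, so $\hat\varphi(k)(\pm ik+D_{L^j})^{-1}$ is the Fourier transform of an integrable operator-valued kernel. Convolving with this kernel and letting $R\to\infty$ gives $\varphi*u=0$. Being bounded, $u$ is independent of $t$.

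The $O(r^{-1})$ kernel of $D_{L^j}$ is one-dimensional ([Mar02]; see [Ber23, Section 7]). It is spanned by the dilation field, which has exact order $r^{-1}$. So $u=0$. ∎

**Lemma 5.3.** *Let $W=\max(\rho^{a'},\rho^a)$ with $-7/6<a'\le a<1$. Let $u$ be a solution on $\mathbf R\times C$ with $\|u\|_W<\infty$. Then $u=\nu_\xi/r$, where $\xi$ is a real combination of the following functions with exponents in $[a',a]$ and $n\in\mathbf Z$:*

- *$\zeta^{n+2/3}$, for $\mathbb D$ with the mixed condition;*
- *$\bar\zeta^{\,n-2/3}$, for $\mathbb D^*$ with the mixed condition;*
- *$e_j\zeta^n$ or $e_j\bar\zeta^{\,n}$, for a constant condition.*

*Proof.* Let $N$ be the $L^2(\Sigma)$ norm of the part of $u$ orthogonal to the eigenvalues $-1$ and $0$. By (2.2), $\Delta N\ge2N/r^2$. We have
$$\Delta(r^{-3/2}\rho^k)=\Big(\frac{3}{4r^2}+\frac{k(k-1)}{\rho^2}\Big)r^{-3/2}\rho^k .$$
So $N_0=r^{-3/2}(\rho^{-2/3}+\rho^{3/2})$ is a strict supersolution. The ratio $N/N_0$ tends to zero at the axis, at the origin and at infinity. Hence $N=0$.

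The component $u_0$ of eigenvalue $0$ now satisfies $\pm\partial_tu_0+J\partial_ru_0=0$. The two terms lie in different eigenspaces, so $u_0$ is constant. It vanishes because $a<1$.

Thus $u=\nu_\xi/r$, with $\xi$ holomorphic or antiholomorphic. Divide $\xi$ by $\zeta^{2/3}$, $\bar\zeta^{-2/3}$ or $e_j$, according to the case. The quotient has real distributional boundary values, so it extends by reflection to $\mathbf C\setminus0$. The mean value inequality gives $|\xi|\lesssim W(\rho)$, and the Laurent expansion gives the claim. ∎

**Lemma 5.4.** *On $\mathbf R\times P$, a solution of $\mathbb Du=0$ with $\|u\|_{a_+}<\infty$, or of $\mathbb D^*u=0$ with $\|u\|_{a_-}<\infty$, vanishes if it satisfies the mixed condition. The same holds for solutions with $|u|\lesssim r^{-1-\delta}$ and a constant condition.*

*Proof.* Under a constant condition, $t\mapsto u_{\varphi(\cdot-t)}$ is a bounded solution of $\pm\partial_t+D_j$. It vanishes because $D_j$ is invertible. Under the mixed condition, the same spectral argument shows that these averages decay like $e^{-2\sigma|t|}$.

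Since $a_\pm>-1$, the distribution $\xi_u$ is also defined across $t=0$. For $\varphi$ supported in $[-R,R]$ with $R$ small, Lemma 2.2(ii) gives
$$|\xi_u(\varphi)|\lesssim R^{1+a_\pm}(\sup|\varphi|+R\sup|\varphi'|).\tag{5.1}$$

Write $\xi_u=\xi_2e_2-\xi_3e_3$, so that $\xi_2$ is supported in $t\ge0$ and $\xi_3$ in $t\le0$. The Laplace transforms $\hat\xi_2$ and $\hat\xi_3$ are holomorphic of polynomial growth on $\operatorname{Re}p\geq-\sigma/2$ and $\operatorname{Re}p\leq\sigma/2$ respectively. By (5.1) and a dyadic decomposition, $\hat\xi_2(p)=O(p^{-1-a_\pm})$ as $p\to+\infty$.

For $\mathbb D$, the Laplace transform of $u$ is $\hat\xi_3(p)u_{-p}$. Hence $\hat\xi_2(p)=m(-p)\hat\xi_3(p)$, that is,
$$\hat\xi_2(p)/H_2(p)=m(0)\,\hat\xi_3(p)/H_3(-p).$$
For $\mathbb D^*$, the transform is $\hat\xi_3(p)u_p$, and
$$\hat\xi_2(p)H_3(p)=m(0)\,\hat\xi_3(p)H_2(-p).$$
In each case the two sides define a polynomial. On the positive axis it is $O(p^{-1/3-a_+})$ in the first case and $O(p^{-5/3-a_-})$ in the second. So it is zero. Therefore $\hat\xi_3=0$ and $u=0$. ∎

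### 5.2 Blow-up along the edges

**Definition 5.5.** A sequence of 4-folds $N_n$ with functions $r,\rho$ has **HL edges** if the following holds uniformly, for some $\gamma'>0$.

- The geometry is bounded at scale $r$.
- Where $r/\rho$ is small, $N_n$ is a graph over $\bigcup_t\{t\}\times L_{c_n(t)}$. The graph, and the difference between the ambient structure and the flat one, have scaled $C^3$ norm $O((r/\rho)^{\gamma'})$.
- On each component of this region, $c_n(t)$ lies on one ray $\mathbf R_{>0}e_j$, and $|c_n^{(k)}|\lesssim|c_n|\rho^{-k}$.

We require $\delta<\gamma'/2$. The constant sequence $M$ has HL edges by Proposition 3.4.

**Lemma 5.6.** *Let $N_n$ have HL edges, and let $W_n$ have uniformly bounded logarithmic slope. Suppose that $\|u_n\|_{W_n}=1$ and $\|\mathbb Du_n\|'_{W_n}\to0$. Let $y_n$ be points at which half of the first supremum is attained. Then:*

(i) *$r(y_n)/\rho(y_n)$ is bounded below.*

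(ii) *Suppose that $N_n$, translated in $t$ and rescaled by $\rho(y_n)$, converges to $\mathbf R\times C$ or $\mathbf R\times P$. Then a subsequence of the normalized $u_n$ converges to a nonzero solution $u$. Along each edge, $\xi_u$ takes values in the line containing $c_n$.*

*The same holds for $\mathbb D^*$.*

*Proof.* Rescale by $r(y_n)$ or by $\rho(y_n)$, and normalize so that $|u_n(y_n)|=1$. Interior estimates give a nonzero limit $u$ which solves the equation.

We first derive the boundary condition whenever the neck collapses in the limit. On a compact interval of an edge, and for small $r$,
$$|u_n|\lesssim r^{-1-\delta},\qquad|\mathbb Du_n|\lesssim r^{-2+\delta}.$$
Let $\varsigma$ be the Jacobi field $\partial L_c/\partial|c|$ at $c=c_n(t)$, transplanted to $N_n$. Then
$$|\varsigma|\lesssim1/r,\qquad\varsigma=\nu_{e_j}/r+O(|c_n|/r^3),\qquad|\mathbb D^*\varsigma|\lesssim r^{-2+\gamma'}.$$

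Pair $\mathbb Du_n$ with $\varphi(t)\chi(r/h)\varsigma$, where $\chi$ is a cutoff equal to 1 near zero, and integrate by parts. The region $\{r\le h\}$ has volume $O(h^3)$. So all terms except the one containing $d\chi$ are
$$O(h^\delta+h^{\gamma'-\delta}+h^{1-\delta}),$$
uniformly in $n$. Let $n\to\infty$ and then $h\to0$. The remaining term gives $\langle\xi_u(\varphi),Je_j\rangle=0$. This proves (ii).

For (i), suppose that $r(y_n)/\rho(y_n)\to0$, and rescale by $r(y_n)$. The limit is a nonzero solution with $|u|\lesssim r^{-1-\delta}$, either on a dilate of $\mathbf R\times L^j$, or on $\mathbf R\times C$ with a constant condition. The first case contradicts Lemma 5.2. The second contradicts Lemma 5.3 with $a=a'=-\delta$. ∎

### 5.3 The kernel and cokernel on $M$

**Proposition 5.7.** *On $M$ the following hold.*

(i) *If $\mathbb D^*u=0$ and $\|u\|_{a_-}<\infty$, then $u=0$.*

(ii) *The space $\mathcal K=\{u:\mathbb Du=0,\ \|u\|_{a_+}<\infty\}$ has dimension at most one.*

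*Proof.* Let $\chi_R$ be a cutoff at $\rho\simeq R$. By Proposition 3.4,
$$\|u\|_{L^2(\rho\simeq R)}\lesssim R^{1+a}\|u\|_a .\tag{5.2}$$

(i) Here $u$ is a 1-form with $d^*u=0$ and $d^+u=0$. Stokes' theorem gives
$$\int\chi_R^2|du|^2\lesssim\int|d\chi_R|^2|u|^2\lesssim R^{2a_-}\to0 .$$
As $M\cong\mathbf R^4$, we have $u=dh$ with $h$ harmonic. The oscillation of $h$ on $\{\rho\simeq R\}$ is $O(R^{a_-+\delta}\log R)$. So $h$ has a limit at infinity and is constant.

(ii) Put $a'=-11/10$. We first show that a solution $(h,\alpha)$ with finite $a'$-norm vanishes. The function $h$ is harmonic and decays, so $h=0$. Then $\alpha$ is closed and self-dual, and it lies in $L^2$ by (5.2). Decompose it into characters of $T^2$.

For a nontrivial character there is a generator $\mathsf X$ with $\mathcal L_{\mathsf X}\alpha=i\alpha$. Then $\alpha=-i\,d(\iota_{\mathsf X}\alpha)$, and
$$\int\chi_R|\alpha|^2\lesssim\int|d\chi_R||\mathsf X||\alpha|^2\to0 .$$

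For the invariant part, let $\mathsf X_2,\mathsf X_3$ generate the circles $\mu_2,\mu_3$. Write $\iota_{\mathsf X_j}\alpha=dh_j$, with $h_j=0$ at the fixed point. Each $h_j$ is invariant, and it vanishes on the side of $M/T^2$ where $\mathsf X_j=0$. So $h_2\,dh_3$ vanishes along the whole boundary of $M/T^2$. Also $|dh_j|\lesssim\rho^{a'+\delta}$ and $|h_j|\lesssim\rho^{1+a'+\delta}$. Therefore
$$\int_M\chi_R|\alpha|^2\simeq\Big|\int_{M/T^2}\chi_R\,dh_2\wedge dh_3\Big|=\Big|\int_{M/T^2}d\chi_R\wedge h_2\,dh_3\Big|\lesssim R^{2(1+a'+\delta)}\to0 .$$
Thus $\alpha=0$.

Now suppose that $\dim\mathcal K\ge2$. Let $W_n=\max\big((\rho/n)^{a'},(\rho/n)^{a_+}\big)$. Choose points $x_n\in M$ for which $x_n/n$ converges to a point of $\mathbf R\times C$ with $\zeta=i$. Choose $u_n\in\mathcal K$ with $\|u_n\|_{W_n}=1$ whose component along $\nu_{\zeta^{-1/3}}$ vanishes at $x_n$. This is one linear condition. Apply Lemma 5.6, and pass to a subsequence.

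If $\rho(y_n)\to\infty$, we obtain a nonzero solution on $\mathbf R\times C$ with the mixed condition. If $\rho(y_n)/n$ tends to $0$ or $\infty$, its weight is $\rho^{a'}$ or $\rho^{a_+}$, which Lemma 5.3 excludes. Otherwise it is a multiple of $\nu_{\zeta^{-1/3}}/r$, which the condition at $x_n$ excludes.

So $\rho(y_n)$ is bounded. Then $n^{a'}u_n$ converges to a nonzero solution on $M$ with finite $a'$-norm, a contradiction. ∎

Fix a compactly supported normal field $g$ on $M$ with
$$\langle g,\partial_t^\perp\rangle_{L^2}\ne0,\qquad\mathcal K\cap g^\perp=0 .$$

## 6 Gluing construction of the Cayley cobordism

In this section we join $M$, the HL smoothings and the flow line $v$ into an approximate solution, and then deform it to a Cayley submanifold.

### 6.1 Approximate Cayley cobordisms

For small $\tau>0$ set
$$\lambda=(c_0\tau)^{3/4},\qquad w=\tau\rho^{2/3}/r^2,\qquad\kappa=\gamma/10 .$$
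The choice of $\lambda$ makes $\xi\approx c_0\tau\zeta^{2/3}$ on $\lambda M$. We use three pieces:

- $X^{\mathrm I}=\lambda M$, on $\{w\ge\tau^{2\kappa},\ |t|\le2\tau^\kappa\}$;
- $X^{\mathrm{II}}=\bigcup_t\{t\}\times L_{\tau\xi_0(t)}$, on $\{w\ge\tau^{2\kappa},\ |t|\ge\tau^\kappa\}$;
- $X^{\mathrm{III}}$, the graph of $\tau v$ over $\mathbf R\times P$, on $\{w\le2\tau^{2\kappa}\}$.

On the first two pieces $r\le\tau^{1/2-\kappa}$. On the overlaps with the third, $\rho\gtrsim\tau^{-3\kappa/2}\lambda$.

By (1.1), (3.4) and Proposition 4.3, the distance between overlapping pieces, divided by $r$, is bounded by a constant times

- $\big((\lambda/\rho)^\gamma+r/\rho+\rho^\gamma\big)^{1/2}w$, for I and II;
- $r^\gamma+(r^\gamma\rho^{-2/3}+w)w$, for II and III;
- $r^\gamma+\big(\rho^\gamma+(\lambda/\rho)^\gamma+w\big)w$, for I and III.

On its overlap, each of these is at most $w$ times a positive power of $\tau$. All pieces have bounded geometry at scale $r$, and $w\ge\tau^{2\kappa}$ on the overlaps. By interpolation, the same conclusion holds in the scaled $C^3$ norm.

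**Definition 6.1.** The **approximate Cayley cobordism** $\tilde X_\tau$ is obtained by joining I to II with a cutoff in $t/\tau^\kappa$, and joining the result to III with a cutoff in $w/\tau^{2\kappa}$.

Similarly, joining $L_{\tau\ell_je_j}$ to the graph of $\tau v_j$ defines a closed 3-fold $\tilde P^j_\tau$ whenever $\tau\ell_j>0$. On $\mathbf R\times\tilde P^j_\tau$ we set $\rho=1$, and we read $|\tau|$ for $\tau$ in all weights and estimates.

On $\tilde X_\tau$ we replace $r$ and $\rho$ by their maxima with $\lambda$. Then
$$\tau\lesssim w\lesssim1,\qquad r/\rho\gtrsim\tau^{1/2}.$$
By Proposition 4.3(ii), the ends of $\tilde X_\tau$ converge exponentially to $\mathbf R\times\tilde P^3_\tau$ and $\mathbf R\times\tilde P^2_\tau$.

These manifolds have HL edges, with $c(t)=\tau\xi_0(t)$ or $c=\tau\ell_je_j$. Indeed, their deviations from the model are $O((r/\rho)^\gamma)$ or positive powers of $\tau$. Every positive power of $\tau$ is bounded by a positive power of $r/\rho$.

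### 6.2 Weighted function spaces and estimates

Let $\|u\|_{(1)}$ be the supremum of $w^{-1}$ times the scaled $C^{1,1/2}$ norm of $u/r$. Let $\|u\|_{(0)}$ be the supremum of $w^{-1}$ times the scaled $C^{0,1/2}$ norm of $u$. For fixed $\tau$ these define the usual spaces of bounded Hölder sections.

Write $\mathfrak F(u)=\mathfrak F(0)+\mathbb Du+Q(u)$. Bounded geometry and $w\lesssim1$ give the **quadratic estimate**
$$\|Q(u)-Q(u')\|_{(0)}\lesssim\big(\|u\|_{(1)}+\|u'\|_{(1)}\big)\|u-u'\|_{(1)}\tag{6.1}$$
for $u,u'$ of small norm.

**Proposition 6.2 (Error estimate).** *There is $\kappa'>0$ such that $\|\mathfrak F(0)\|_{(0)}\lesssim\tau^{\kappa'}$, on $\tilde X_\tau$ and on $\mathbf R\times\tilde P^j_\tau$.*

*Proof.* Piece I is Cayley for the flat structure, so its error is $O(r+\tau)$. Piece II has the additional error $O(\tau|\xi_0'|/r)=O(wr/\rho)$. On piece III the linear terms cancel, and Proposition 4.3(iv) bounds the rest by $O(w^2)$. The cutoffs contribute the discrepancies estimated in Section 6.1.

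In its own region, each of these terms is at most $w$ times a positive power of $\tau$. The same holds for their scaled derivatives. ∎

We now choose $\delta$ so small that, in addition, $4\delta<\kappa'$. Let $g_\tau$ be the field $g$ transplanted to $\lambda M\subset\tilde X_\tau$.

**Proposition 6.3 (Linear estimate I).** *For small $\tau$ and bounded sections $u$ on $\tilde X_\tau$,*
$$\|u\|_{a_+}\lesssim\|\mathbb Du\|'_{a_+}\quad\text{if }u\perp g_\tau,\qquad\qquad\|u\|_{a_-}\lesssim\|\mathbb D^*u\|'_{a_-}.$$
*On $\mathbf R\times\tilde P^j_\tau$ both estimates hold with no orthogonality condition.*

*Proof.* If an estimate fails along $\tau_n\to0$, we may apply Lemma 5.6. Thus $r(y_n)\simeq\rho(y_n)$, and along a subsequence one of three cases occurs.

1. $\rho(y_n)\simeq\lambda$. The rescaled limit is a nonzero solution on $M$. For $\mathbb D$ it lies in $\mathcal K\cap g^\perp=0$. For $\mathbb D^*$ it contradicts Proposition 5.7(i).
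2. $\lambda\ll\rho(y_n)\ll1$. The limit is a nonzero solution on $\mathbf R\times C$ with the mixed condition. This contradicts Lemma 5.3, because $a_+\notin\mathbf Z+\frac23$ and $a_-\notin\mathbf Z-\frac23$.
3. $\rho(y_n)\simeq1$. The limit is a nonzero solution on $\mathbf R\times P$. It satisfies the mixed condition if $t(y_n)$ is bounded, and a constant condition otherwise. Both contradict Lemma 5.4.

On the cylinders only the third case occurs, with a constant condition. ∎

**Proposition 6.4 (Linear estimate II).** *For small $\tau$, the operator $\mathbb D$ is invertible on $\mathbf R\times\tilde P^j_\tau$. On $\tilde X_\tau$ its restriction to $g_\tau^\perp$ is invertible. In both cases the inverse has norm $O(\tau^{-2\delta})$ from $\|\cdot\|_{(0)}$ to $\|\cdot\|_{(1)}$.*

*Proof.* On the cylinders, $\mathbb D$ and $\mathbb D^*$ are translation invariant and have no bounded kernel. By the theory of elliptic operators on cylindrical ends [LM85, MP78], they are invertible. By the same theory, $\mathbb D$ and $\mathbb D^*$ are Fredholm on $\tilde X_\tau$, their kernels decay exponentially, and the range of each is the annihilator of the kernel of the other.

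Proposition 6.3 now shows that $\mathbb D$ is surjective on $\tilde X_\tau$ and injective on $g_\tau^\perp$. It remains to see that $g_\tau$ is not orthogonal to $\ker\mathbb D$.

Suppose it were, along a sequence $\tau\to0$. Then $g_\tau=\mathbb D^*u_\tau$. Rescale by $\lambda$ and use the estimate for $\mathbb D^*$ to pass to a limit. This gives $u$ on $M$ with $\mathbb D^*u=g$ and $\|u\|_{a_-}<\infty$. Since $\mathbb D\partial_t^\perp=0$, pairing with $\chi_R\partial_t^\perp$ and using (5.2) and Proposition 3.4(ii) gives
$$|\langle g,\partial_t^\perp\rangle|\lesssim R^{-1}R^{1+a_-}R^{2/3}=R^{-1/6}\to0 .$$
This contradicts the choice of $g$.

Finally, $\rho/r\lesssim\tau^{-1/2}$ and $r\gtrsim\tau^{3/4}$. So converting between the two families of weights costs at most $\tau^{-\delta/2}\tau^{-3\delta/4}$. Proposition 6.3 and the scaled Schauder estimates give the stated bound. ∎

### 6.3 Proof of the main theorem

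**Proof of Theorem 1.3.** Apply the contraction principle, using (6.1) and Propositions 6.2 and 6.4. Since $4\delta<\kappa'$, the equation $\mathfrak F(u)=0$ has a solution $u\in g_\tau^\perp$ on $\tilde X_\tau$ with
$$\|u\|_{(1)}\lesssim\tau^{\kappa'-2\delta}.$$
It is unique in a ball of radius comparable to $\tau^{2\delta}$. It is smooth by elliptic regularity, and its graph $X_\tau$ is embedded because $u/r$ is $C^1$-small. The bound on $u$ gives (iv).

The same argument gives a solution $u_j$ on $\mathbf R\times\tilde P^j_\tau$. By uniqueness it is independent of $t$, so it defines an associative $P^j_\tau$. The linearization at $u_j$ differs from $\mathbb D$ by $o(\tau^{2\delta})$ and is still invertible. Hence $P^j_\tau$ is unobstructed. It is the Dehn filling along $\mu_j$ by construction. This proves (i).

Any limit of translates of $u$ as $t\to\pm\infty$ solves the equation on the corresponding cylinder and lies in the uniqueness ball. So it equals $u_2$ or $u_3$. Thus $X_\tau$ converges to $\mathbf R\times P^2_\tau$ and $\mathbf R\times P^3_\tau$ at its two ends. The convergence is exponential because the limits are nondegenerate, by the standard argument of [Don02, Section 4.2].

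The linearization at $u$ is likewise invertible on $g_\tau^\perp$. So it is surjective with one-dimensional kernel, and this kernel contains the nonzero field $\partial_t^\perp$. This proves (iii).

It remains to identify the cobordism. By construction and Theorem 1.6, the truncation of $X_\tau$ is the union of $[-T,T]\times P^o$ with a $T^2$-manifold whose orbit space is a rectangle. One side of the rectangle is glued to $[-T,T]\times\partial P^o$. Along the opposite side the isotropy group is first $\mu_3$, then $T^2$ at one point, and then $\mu_2$.

The trace of surgery on the core of the $\mu_3$-filling, with framing $\mu_2$, has the same description. So the two are diffeomorphic [OR70]. The form $\Phi_\tau$ orients the ends as $dt\wedge\phi_\tau$, so the oriented boundary is $-P^3_\tau\sqcup P^2_\tau$. This proves (ii). ∎

## Appendix A Lemma on almost conformal maps

The following lemma was used in Lemma 3.2. It needs no control of $\partial_tF$ near the real axis, where the equation of Lemma 2.1 degenerates.

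**Lemma A.1.** *Let $F(t+is)$ be a continuous injective map of the closed unit disc to itself. Suppose that it is smooth off the real axis, commutes with conjugation, and satisfies, for some $h\in(0,1]$,*
$$\|\partial_sF\|_{L^2}+\|\nabla F\|_{L^2(|s|>h)}\lesssim1,\qquad\|\bar\partial F\|_{L^2(|s|>h)}\lesssim h .$$
*Then there is a holomorphic function $G$ on the disc, real on the real axis, with*
$$\|F-G\|_{L^{3/2}}+\sup_{|\zeta|\le1/2}|F-G|\lesssim h^{1/60}.$$

*Proof.* We may assume that $h$ is small. As a distribution, $\bar\partial F=g_1+\partial_tg_2$, where
$$g_1=\mathbf 1_{|s|>h}\,\bar\partial F+\tfrac i2\mathbf 1_{|s|\le h}\,\partial_sF,\qquad g_2=\tfrac12\mathbf 1_{|s|\le h}\,F .$$
Both are $O(h^{1/6})$ in $L^{3/2}$. The Cauchy and Beurling transforms are bounded on $L^{3/2}$ of the disc. Hence $F=G+E$, with $G$ holomorphic and $\|E\|_{L^{3/2}}\lesssim h^{1/6}$. After symmetrizing, $G$ is real on the real axis. It is bounded in $C^1$ on $|\zeta|\le3/4$.

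Let $l=h^{1/30}$ and $|\zeta_0|\le1/2$. By Fubini's theorem there is a rectangle around $\zeta_0$ with the following properties:

- its sides are at distance between $l$ and $2l$ from $\zeta_0$;
- its horizontal sides avoid $\{|s|\le h\}$;
- on each side, $\|E\|_{L^{3/2}}\lesssim l^{13/3}$, and the tangential derivative of $E$ has $L^2$ norm $O(l^{-1/2})$.

Averaging over subintervals of length $l^2$ gives $|E|\lesssim l^3+l^{1/2}$ on the sides. So $|F-G(\zeta_0)|\lesssim l^{1/2}$ on the boundary of the rectangle. As $F$ is an open map, the same bound holds at $\zeta_0$. ∎
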